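# Approximation schemes for node-weighted and directed Steiner trees in planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time approximation scheme (PTAS) for Steiner tree in planar graphs with arbitrary edge and node weights, and for its prize-collecting version. The best previous ratios were 2.4 and 2.88+ε. We also give a quasi-polynomial-time approximation scheme (QPTAS) for directed Steiner tree in planar digraphs, where the best previous ratio was O(log k) for k terminals. Neither algorithm uses a spanner or a metric embedding.

## 1. Introduction

Fukunaga [14] studies covering problems in which a solution pays for its edges, for the nodes they touch, and for the demands it leaves unmet. In general graphs, node weights make many such problems as hard as set cover. On trees, he shows that two of them keep their edge-weighted guarantees. We ask whether the same holds for the central node-weighted problem, Steiner tree, in planar graphs.

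With edge weights only, planar Steiner tree has a PTAS by Borradaile, Klein and Mathieu [5]. So does its prize-collecting version [2]. Le [19] recently obtained randomized PTASes for edge-weighted Steiner tree and k-MST in all minor-free classes.

With node weights, only constant factors were known. Demaine, Hajiaghayi and Klein [12] obtained 6, Moldenhauer [23] obtained 3, and Berman and Yaroslavtsev [3] obtained 2.4. Byrka et al. [6] gave a PTAS for a special family of 0/1 weights. They highlight the general case as open and show where spanner constructions fail for it.

Directed Steiner tree is more general still. In planar digraphs, Friggstad and Mousavi [13] gave an O(log k)-approximation, and Chekuri et al. [10] bounded the gap of the natural LP by O(log² k).

### Results

Subdividing edges turns edge weights into node weights and preserves planarity, so we use node weights only. An instance consists of a planar graph G=(V,E) on n vertices, a root r, and nonnegative integer weights w and penalties π on V. A *solution* is a vertex set T containing r such that every vertex of T is reachable from r in G[T]. Its cost is

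$$\operatorname{cost}(T)=w(T)+\pi(V\setminus T).$$

We identify a subgraph with its vertex set when taking weights. Steiner tree is the case where terminals have a prohibitive penalty and all other vertices have penalty zero. Throughout, 0<ε≤1/2.

**Theorem 1.** Edge- and node-weighted Steiner tree in undirected planar graphs has a deterministic (1+ε)-approximation running in time $n^{O(\varepsilon^{-1}\log(1/\varepsilon))}$. The prize-collecting version has one running in time $n^{O(\varepsilon^{-2}\log(1/\varepsilon))}$.

**Theorem 2.** Edge- and node-weighted directed Steiner tree in planar digraphs has a deterministic (1+ε)-approximation running in time

$$n^{O(\varepsilon^{-2}\log^3 n\,\log^2(\varepsilon^{-1}\log n))}.$$

This remains true with arbitrary penalties and with a quota requiring at least q vertices of a given set K. The quota is met exactly as stated, not approximately.

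Running times omit a factor polynomial in the input length.

| Planar problem | Best previous ratio | This paper |
|---|---|---|
| Node-weighted Steiner tree | 2.4 [3] | PTAS |
| Node-weighted prize-collecting Steiner tree | 2.88+ε [7] | PTAS |
| Directed Steiner tree | O(log k) [13] | QPTAS |
| Node-weighted k-MST | 4+ε [8] | QPTAS |

The previous algorithms run in polynomial time. To our knowledge, no better ratios were known even in quasi-polynomial time.

Theorem 2 implies that planar directed Steiner tree is not APX-hard unless NP has quasi-polynomial-time algorithms. Taking the union of an in-tree and an out-tree also gives a quasi-polynomial (2+ε)-approximation for planar strongly connected Steiner subgraph.

### Methods and credit

For Theorem 1 we start from an approximate solution A. We repeatedly buy a family of cycles that is cheap compared with the part of A it encloses. When no such family remains, some near-optimal tree F has the property that A∪F is O_ε(1)-outerplanar. A dynamic program then competes with F without knowing it.

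Buying cycles that are cheap relative to their contents is an idea used by Cohen-Addad et al. [11]. With node weights, many cycles may share one expensive vertex. We therefore search for whole families of cycles, which turns out to be a minimum cut problem. Dynamic programming over the union of a known and an unknown solution comes from the exact algorithms of Klein and Marx [18] and of Marx, Pilipczuk and Pilipczuk [22]. The new link between the two ideas is Lemma 6.

For Theorem 2 we buy separator paths as in [13], and we guess cheap separators in the style of Adamaszek and Wiese [1]. Our paths start at vertices of the unknown optimum rather than at the root. They are therefore short, but they could depend on one another cyclically. The new ingredient is an ordered form of region growing [15, 20] that prevents such cycles (Lemma 11).

## 2. The PTAS

Fix a plane embedding of G with r on the outer face. A *guide* is a tree A⊆G that contains r and every vertex of positive penalty. Since A is itself a solution, OPT≤w(A). If A has no edge then {r} is optimal, so we may ignore that case.

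**Proposition 3.** Given a guide A and a rational δ∈(0,1/2], one can find a solution of cost at most OPT+2δw(A) in time $n^{O(\delta^{-1}\log(1/\delta))}$.

The *layers* of a plane graph are defined by peeling. The set V₁ consists of the vertices on the outer face, V₂ of those on the outer face after deleting V₁, and so on. The graph is *d-outerplanar* if it has at most d layers. We use two standard facts.

* The layer number of v is the least number of vertices, including v, on a curve from v to infinity that meets the drawing only at vertices. In particular, layer numbers do not increase in subgraphs.
* A d-outerplanar graph has treewidth at most 3d−1 [4].

### 2.1 Competing with an unknown tree

List the vertices of A as t₁=r, t₂, …, t_N, in order of first appearance on a walk around the plane tree A. Let P be the abstract path t₁t₂…t_N. Its edges need not belong to G.

**Lemma 4.** Given b, one can find in time $n^{O(b)}$ a solution whose cost is at most cost(F) for every tree F⊆G with the following property: F contains r, and F∪P has a tree decomposition whose bags all contain r and have size at most b.

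*Proof.* A *state* is a triple (X,B,Π), where

* X is a union of at most b intervals of P;
* B⊆V contains r and has size at most b;
* Π is a partition of B.

There are $n^{O(b)}$ states. We derive states, each with a value, by the following rules. A rule applies only when its result is a state.

1. Start with X=∅, B={r} and value 0.
2. Add a new vertex to B as a singleton block.
3. Merge two blocks that are joined by an edge of G.
4. Remove from B a vertex v≠r whose block is not a singleton. Add w(v) to the value, and add v to X if v∈P.
5. Add a vertex t∈P to X, and add π(t) to the value.
6. Combine two derived states with the same B. Take the union of their sets X, the join of their partitions, and the sum of their values.

No rule decreases a value, so a cheapest derivation need not repeat a state along a branch. Repeated relaxation therefore finds cheapest derivations of all states in time $n^{O(b)}$.

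Consider a derivation of (X,B,Π) with value z, and let Y be the set of vertices removed by rule 4. Each rule preserves three invariants:

* every component of G[Y∪B] meets B;
* every block of Π lies in one component of G[Y∪B];
* w(Y)+π(X∖Y)≤z.

Call the state with X=V(P)∖{r} and B={r} *final*. A derivation of it with value z yields the solution Y∪{r}, of cost at most z+w(r). We output the solution given by a cheapest derivation.

Now let F be as in the statement. Take a nice tree decomposition of F∪P with edge-introduction nodes, with r in every bag, and with root and leaf bags equal to {r}. To each node assign the following triple:

* B is the set of vertices of F in the bag;
* X is the set of vertices of P forgotten so far;
* Π records connectivity through the edges of F introduced so far.

The set X is a union of components of P minus the bag. There are at most b such components, because the bag contains t₁. So the triple is a state.

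Each of these states equals its child's state or follows from its children's states by one rule. Forgetting a vertex of P∖F is rule 5. Forgetting v∈F is rule 4. The block of v is not a singleton, because the F-path from v to r has already been introduced as far as its next vertex in the bag. We obtain a derivation of the final state with value cost(F)−w(r). ∎

**Lemma 5.** Let F⊆G be a tree containing r. If the plane graph A∪F is d-outerplanar, then F has the property in Lemma 4 with b=27d+1.

*Proof.* Draw a small circle around each vertex of A∪F. Turn the crossings of circles with edges into vertices, called *ports*, and turn the circular arcs into edges. Call the resulting plane multigraph J.

A curve passing through an original vertex can be rerouted to enter and leave its circle at ports. Hence J is 3d-outerplanar, and it has a tree decomposition with bags of size at most 9d.

Trace the walk around A in J, starting at a port of r. Follow an edge of A to the next circle, follow that circle to the next port belonging to an edge of A, and repeat. Stop just before the walk closes. It visits only ports, visits each at most twice, and first meets the circles in the order t₁,…,t_N.

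Add to J a new path with one vertex for each visit of this walk. Join each tᵢ to the new vertex representing the first visit to its circle. Put each new vertex in every bag that contains its port. This gives a tree decomposition of the enlarged graph with bags of size at most 27d.

The graph F∪P is a minor of the enlarged graph: F is present as a subdivision, and P is obtained by contracting segments of the new path into the vertices tᵢ. Finally, add r to every bag. ∎

### 2.2 Instances without sparse sets

Let μ(v)=w(v) for v∈A and μ(v)=0 otherwise. For S⊆V, let in(S) be the set of vertices lying strictly inside some cycle of G[S]. Call S *sparse* if

$$w(S)<\delta\,\mu(\operatorname{in}(S)).$$

**Lemma 6.** Suppose that every sparse set contains a vertex of the outer face of G. Then there is a tree F′ containing r such that cost(F′)≤OPT+δw(A) and A∪F′ is O(δ⁻¹log(1/δ))-outerplanar.

*Proof.* Let F be a spanning tree of an optimal solution. Let H=A∪F, with layers V₁,V₂,…. Then w(H)≤2w(A) and r∈V₁. Write $V_{>i}$ and $V_{\le i}$ for the corresponding unions of layers, and fix i≥2.

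Every vertex of $V_{>i}$ lies in a bounded face of $H[V_i]$. All vertices of $H[V_i]$ are on its outer face, so each bounded face is the interior of a cycle. Hence $V_{>i}\subseteq\operatorname{in}(V_i)$. The set $V_i$ avoids the outer face of G, so it is not sparse. Therefore

$$\mu(V_{>i})\le w(V_i)/\delta. \tag{1}$$

We now replace the deep part of F by the deep part of A. Take the union of

* $F[V_{\le i}]$,
* $H[V_i]$, and
* the edges of A with an endpoint in $V_{>i}$.

Let $F_i$ be a spanning tree of the component of r in this union. We claim that $F_i$ contains every vertex common to F and A. Note that all H-neighbors of $V_{>i}$ lie in $V_i\cup V_{>i}$.

First let t be any vertex of $F\cap V_{\le i}$. Each excursion of the F-path from r to t into $V_{>i}$ stays in one bounded face of $H[V_i]$. It can be rerouted along the cycle bounding that face. Thus $t\in F_i$.

Next let $t\in F\cap A\cap V_{>i}$, and let C bound the face of $H[V_i]$ containing t. The F-path from r to t meets C, so by the first case all vertices of C belong to $F_i$. The A-path from t to r stays in $V_{>i}$ until it meets C. Thus $t\in F_i$, proving the claim.

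Only vertices of A have positive penalty, so $F_i$ pays no more penalty than F. Consequently

$$\mathrm{OPT}\le\operatorname{cost}(F_i)\le \mathrm{OPT}-w(F\cap V_{>i})+w(V_i)+\mu(V_{>i}). \tag{2}$$

Put $m_i=w(V_{>i})$. Using (2) and then (1),

$$m_i\le w(F\cap V_{>i})+\mu(V_{>i})\le w(V_i)+2\mu(V_{>i})\le \frac3\delta\,(m_{i-1}-m_i).$$

Hence $m_i\le m_{i-1}/(1+\delta/3)$ for every i≥2.

Choose $i=2+\lceil\log_{1+\delta/3}(2/\delta)\rceil$. Since m₁≤2w(A), we have $m_{i-1}\le\delta w(A)$. By (2),

$$\operatorname{cost}(F_i)\le \mathrm{OPT}+m_{i-1}\le\mathrm{OPT}+\delta w(A).$$

Finally, $A\cup F_i$ is a subgraph of H, so i rounds of peeling remove all its vertices in $V_{\le i}$. What remains is a subgraph of A. This is a forest, and one more round removes it. Thus $A\cup F_i$ is (i+1)-outerplanar. ∎

Lemmas 4, 5 and 6 give the following.

**Corollary 7.** Under the hypothesis of Lemma 6, a solution of cost at most OPT+δw(A) can be found in time $n^{O(\delta^{-1}\log(1/\delta))}$.

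### 2.3 Finding and removing sparse sets

**Lemma 8.** Given R⊆V, one can find a sparse subset of R, or determine that none exists, in polynomial time.

*Proof.* Build a network with a source s, one node for each face of G, and two nodes v⁻ and v⁺ for each vertex v. The outer face is the sink. The arcs are:

* s→v⁺, of capacity δμ(v);
* v⁻→v⁺, of capacity w(v) if v∈R and ∞ otherwise;
* f→v⁻ and v⁺→f, of capacity ∞, whenever the face f is incident with v.

Suppose we delete the arcs v⁻→v⁺ for all v in some S⊆R. Two faces of G lie in the same face of G[S] exactly when they are joined by a sequence of faces in which consecutive faces share a vertex outside S. So v⁺ can reach the sink exactly when v lies in the closure of the unbounded face of G[S]. This is equivalent to v∉in(S).

The minimum cut therefore has value

$$\min_{S\subseteq R}\ \bigl[w(S)+\delta\mu(V\setminus\operatorname{in}(S))\bigr].$$

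This is less than δμ(V) exactly when R has a sparse subset, and in that case a minimum cut gives one. ∎

*Proof of Proposition 3.* We use induction on the number of vertices. If no sparse set exists, apply Corollary 7.

**Choosing an innermost sparse set.** Otherwise, take a sparse set S. Let C₁,…,C_ℓ be the cycles of G[S] whose closed discs are maximal under inclusion.

Their open discs are pairwise disjoint. Indeed, two cycles whose discs overlap without being nested have a 2-connected union, and the outer cycle of that union encloses both. It follows that no vertex of any $C_j$ lies in in(S).

Replace S by the vertex set of these cycles. This does not change in(S), so S remains sparse.

If in(S) has a sparse subset S′, replace S by S′ and repeat the procedure. Every cycle of G[S′] lies in one of the open discs. Hence in(S′)⊆in(S), and the inclusion is strict because in(S′) omits the vertices of the maximal cycles of G[S′].

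After at most n repetitions, S is sparse and in(S) has no sparse subset. Let $U_j$ be the set of vertices strictly inside $C_j$, and let U=in(S). Then U is the disjoint union of the $U_j$. It is nonempty and does not contain r.

**Inner instances.** For each j, take the part of G drawn in the closed disc of $C_j$. Set weights and penalties on $C_j$ to zero, and choose a root $r_j\in C_j$. Let $\mathrm{OPT}_j$ be the optimum of this instance.

The set $C_j\cup(A\cap U_j)$ is connected, so a spanning tree of it is a guide of weight $\mu(U_j)$. No subset of $U_j$ is sparse, so Corollary 7 applies.

We may add $C_j$ to the resulting solution for free, and we use $C_j$ alone if that is cheaper. This gives a solution $T_j\supseteq C_j$ of cost

$$z_j\le\min\{\pi(U_j),\ \mathrm{OPT}_j+\delta\mu(U_j)\}. \tag{3}$$

**Outer instance.** Delete U and set the weights on S to zero. For each j, increase the penalty of $r_j$ by $g_j=\pi(U_j)-z_j\ge0$. Write cost₀ and OPT₀ for the cost function and optimum of this instance.

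The set A∖U, together with all cycles $C_j$ that meet A, is connected. Let A₀ be a spanning tree of it. If $g_j>0$, then A meets $U_j$ and hence $C_j$, so $r_j\in A_0$. Thus A₀ is a guide, and its new weight is at most w(A)−μ(U).

By induction we find a solution T₀ with

$$\operatorname{cost}_0(T_0)\le\mathrm{OPT}_0+2\delta\bigl(w(A)-\mu(U)\bigr). \tag{4}$$

**Combining the solutions.** Let T be the union of T₀ and all $T_j$ with $r_j\in T_0$. This set is connected. If $r_j\notin T_0$, then T pays $\pi(U_j)=z_j+g_j$ inside $C_j$, and $g_j$ is already counted in cost₀(T₀). Therefore

$$\operatorname{cost}(T)\le\operatorname{cost}_0(T_0)+\sum_j z_j+w(S). \tag{5}$$

Let F be an optimal solution of the original instance. The set F∖U, together with the cycles $C_j$ that meet F, is a solution of the outer instance. It costs at most what F pays on V∖U, plus $g_j$ for each cycle that F misses. There are two cases for each j.

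* If F misses $C_j$, it also misses $U_j$. Then $g_j+z_j=\pi(U_j)$ is exactly what F pays on $U_j$.
* If F meets $C_j$, we use the fact that $C_j\cup(F\cap U_j)$ solves the inner instance. By (3), $z_j$ is at most what F pays on $U_j$, plus $\delta\mu(U_j)$.

Summing over j gives

$$\mathrm{OPT}_0+\sum_jz_j\le\mathrm{OPT}+\delta\mu(U). \tag{6}$$

Since w(S)<δμ(U), inequalities (4), (5) and (6) give cost(T)≤OPT+2δw(A).

There are at most n rounds. Each uses polynomially many minimum cuts and calls to Corollary 7. Weights and penalties remain integers, and their totals do not increase. The time bound follows. ∎

### 2.4 Proof of Theorem 1

**Steiner tree.** Choose a terminal as the root, and give every terminal penalty 2w(V)+1. Use the 2.4-approximation of [3] as the guide, and set δ=ε/5. Proposition 3 returns a solution of cost at most (1+ε)OPT≤2w(V). This solution must contain every terminal.

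**Prize-collecting Steiner tree.** We need a cheap tree that contains nearly all the penalty collected by an optimum. As in the edge-weighted case [2], we obtain it by scaling penalties. We use the following theorem of Byrka, Lewandowski and Moldenhauer [7]: in a planar instance, one can find in polynomial time a solution T with

$$w(T)+3\pi(V\setminus T)\le3\,\mathrm{OPT}.$$

Let η=ε/2, and let A initially be this solution. Then w(A)≤3OPT and π(V∖A)≤OPT.

Define w′=w and π′=π/η outside A, and set both to zero on A. Apply the theorem to (w′,π′) to obtain T. Rearranging its guarantee shows that every solution F satisfies

$$w'(T)+3\pi'(F)\le3w'(F)+3\pi'(T). \tag{7}$$

If T⊆A, stop. Otherwise replace A by A∪T and repeat with updated w′ and π′. There are at most n rounds.

Taking F={r} in (7) gives w(T∖A)≤3π(T∖A)/η in every round. Hence the final set A satisfies

$$w(A)\le(3+3/\eta)\,\mathrm{OPT}\le6\,\mathrm{OPT}/\eta.$$

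In the last round π′(T)=0. Taking F to be an optimum of the original instance gives π(F∖A)≤η·OPT.

Now set the penalties outside A to zero, so that a spanning tree of A is a guide. Apply Proposition 3 with δ=η²/12. In the original instance, the result costs at most

$$w(F)+\pi(A\setminus F)+2\delta w(A)+\pi(V\setminus A)=\mathrm{OPT}+\pi(F\setminus A)+2\delta w(A).$$

This is at most (1+2η)OPT=(1+ε)OPT. ∎

## 3. The QPTAS for planar digraphs

In this section G is a digraph whose underlying graph is planar. The words "connected" and "component" refer to the underlying graph.

### 3.1 A separator lemma

The following lemma is stated by Le [19], who derives it from [9]. It is related to the Voronoi separators of Marx and Pilipczuk [21]. We include a proof.

**Lemma 9.** There is an absolute constant c with the following property. Suppose a planar graph has nonnegative vertex masses and a spanning forest consisting of m rooted trees. Then there are at most c√m root-to-vertex paths in the forest whose deletion leaves components each having at most half the total mass.

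*Proof.* We may assume that the graph is a simple triangulation with at least three vertices. Assign the mass of each vertex to one incident triangle.

Let Γ be the dual graph without the duals of the forest edges. It is connected, and by Euler's formula it has m−1 more edges than a spanning tree. Repeatedly deleting leaves and suppressing vertices of degree two leaves O(m) vertices. By the planar separator theorem [17], Γ has treewidth O(√m). Hence there is a set 𝒵 of O(√m) triangles such that each component of Γ−𝒵 has at most half the mass.

Delete the root paths of all corners of the triangles in 𝒵. If a vertex v survives, its subtree of descendants contains none of these corners. Walk around that subtree in the plane. The walk visits every triangle incident with v and no triangle of 𝒵. The only forest edge it can cross is the parent edge of v, and it crosses that edge once.

Omitting this crossing leaves a walk in Γ−𝒵. So all triangles at v lie in one component of Γ−𝒵. Adjacent vertices share a triangle, so the mass of each surviving component lies in one component of Γ−𝒵. ∎

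### 3.2 Tasks and splits

A *task* consists of:

* a vertex set U;
* an ordered list S₁,…,S_p of nonempty connected *source sets*, disjoint from one another and from U;
* a set of *demands* (t,a), with t∈U and 1≤a≤p;
* a quota q.

Write S for the union of the source sets. For Y⊆U, the *rank* of y∈Y is the least a such that some directed path from $S_a$ to y has all vertices except the first in Y. Vertices of $S_a$ are given rank a.

The set Y is *feasible* if every vertex of Y has a rank, |Y∩K|≥q, and every demand (t,a) has t∈Y with rank at most a. Its cost is w(Y)+π(U∖Y).

The original problem is the task with U=V∖{r}, S₁={r} and no demands. We account for the root's weight and its contribution to the quota separately.

**Carvings.** A *carving* is a sequence of disjoint *cells* C₁,…,C_m, constructed in order. Let $R_j=U\setminus(C_1\cup\dots\cup C_{j-1})$.

Cell j has a *seed*, which is either a source set or a single vertex of $R_j$. A seed of the second kind is called *new*. The first seed is S₁. Each source set is used as a seed exactly once, in the given order.

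Let $d_j(x)$ be the least weight of a directed path from the seed to x, using only vertices of the seed and $R_j$, and not counting the first vertex. Put $d_j(x)=\infty$ if there is no such path. The cell is

$$C_j=\{x:d_j(x)\le\rho_j\}$$

for some finite radius $\rho_j\ge0$. The cells need not cover U.

In each cell, fix a shortest-path forest rooted at the vertices of the seed, breaking ties by a fixed rule. The forest path ending at x is the *spoke* of x.

*Phase a* consists of the cell seeded by $S_a$ and all following cells before the next source set is used. Let e(a) be the index of its last cell.

**Splits.** Fix an integer M≥2, to be chosen later. A *split* specifies:

1. a carving with at most M new seeds;
2. at most c√m spokes, whose vertices in U form a set Q;
3. an in-neighbor $\hat v$ of each new seed v∈Q;
4. a quota for each component U′ of $G[(\bigcup_jC_j)\setminus(S\cup Q)]$.

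The *new source sets* are the nonempty sets $C_j\cap(S\cup Q)$, in order of j. Each is connected, and there are at most p+c√m of them. We label them by j and measure ranks in the subtasks by these labels. Consecutive renumbering changes nothing.

The split has two kinds of *obligations*:

* (t,e(a)), for every demand (t,a);
* $(\hat v,j-1)$, for every new seed v∈Q, where $C_j$ is the cell of v.

The second kind requires the purchased spokes in a newly seeded cell to be reached from a strictly earlier cell.

The split is *valid* if the following conditions hold.

* Each component U′ has size at most |U|/2.
* The component quotas sum to at least q−|Q∩K|.
* For each obligation (t,ℓ), the vertex t lies in a cell. If t∈S∪Q, that cell has index at most ℓ.

Each component U′ defines a *subtask*. It has all the new source sets and its assigned quota. Its demands are the obligations whose vertices lie in U′.

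**Lemma 10.** Given a valid split and a feasible solution $Y_{U'}$ of each subtask, the set $Y=Q\cup\bigcup Y_{U'}$ is feasible. Its cost is

$$w(Q)+\pi\Bigl(U\setminus\bigcup_jC_j\Bigr)+\sum_{U'}\operatorname{cost}(Y_{U'}). \tag{8}$$

*Proof.* The cost formula and the quota are immediate.

We show by induction on j that every vertex of the new source set labeled j has rank, with respect to Y and the original sources, at most the phase of cell j. If the seed is $S_a$, its spokes establish this.

Suppose instead that the seed is a new seed v∈Q. By the obligation $(\hat v,j-1)$, the vertex $\hat v$ either belongs to a new source set with label less than j, or is reached from such a set through a subtask solution. By induction, $\hat v$ has rank at most the phase of cell j. The arc $\hat v\to v$ and the spokes give the same bound for the whole set labeled j.

Every vertex of a subtask solution is reached from a new source set, so every vertex of Y has a rank. For a demand (t,a), the obligation (t,e(a)) ensures that t lies in, or is reached from, a new source set of phase at most a. Thus t∈Y and its rank is at most a. ∎

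### 3.3 A cheap split exists

**Lemma 11.** Suppose p≤M and Y is feasible. There is a valid split such that Y∩U′ is feasible for each subtask, and with these solutions (8) is at most (1+η)cost(Y), where

$$\eta=\frac{c\sqrt{2M}\,(1+\ln M)}{M}.$$

*Proof.* Search through Y first from S₁, then from S₂, and so on. This gives each y∈Y a parent par(y)∈Y∪S. If y has rank a, following parents from y passes only through vertices of rank a and ends in $S_a$.

**The seeds.** In phase a, first carve the cell seeded by $S_a$. While some vertex of Y of rank a is uncovered, choose such a vertex whose proper ancestors are all covered, and carve a cell with it as the new seed. Whatever radii are used, two properties hold.

(i) Every vertex of rank at most a lies in a cell of index at most e(a). In particular, the cells cover Y.

(ii) Every proper ancestor of the new seed of $C_j$ lies in a cell of index less than j.

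**The radii.** Put W=w(Y) and Δ=(1+ln M)W/M. We choose radii at most Δ so that there are at most M new seeds. If W=0, radius zero requires no new seeds. So assume W>0.

When carving cell j, define

$$f_j(\rho)=\bigl|\{x\in Y\cap R_j:\ d_j(\operatorname{par}(x))\le\rho<d_j(\operatorname{par}(x))+w(x)\}\bigr|,$$

$$g_j(\rho)=\int_0^\rho f_j(s)\,ds.$$

The value $g_j(\rho)$ is at most the total weight of the vertices of Y whose parents lie in the ball of radius ρ. In particular, $g_j(\rho)\le W$.

We claim that some $\rho_j\in[0,\Delta]$ satisfies

$$f_j(\rho_j)\le (M/W)\,g_j(\rho_j). \tag{9}$$

Otherwise the integer $f_j$ is at least 1 throughout [0,Δ], so $g_j(W/M)\ge W/M$. Also $(\ln g_j)'>M/W$ at all but finitely many points of [W/M,Δ]. Integrating gives $g_j(\Delta)>(W/M)e^{\ln M}=W$, a contradiction. We use a radius satisfying (9).

Let v be a new seed, and let $C_j$ be the earlier cell containing its parent. Since v was left uncovered by that cell,

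$$d_j(\operatorname{par}(v))\le\rho_j<d_j(v)\le d_j(\operatorname{par}(v))+w(v).$$

So v is counted by $f_j(\rho_j)$. Each vertex of Y has one parent and the cells are disjoint, so $\sum_jg_j(\rho_j)\le W$. By (9), there are at most M new seeds. Hence m≤p+M≤2M.

**The separator.** Take the subgraph induced by the cells and contract each source set to a single vertex. The result is planar, and the spokes form a spanning forest with m rooted trees. Apply Lemma 9 with mass 1 on the vertices of U and mass 0 elsewhere. This gives at most c√m spokes such that every component U′ has size at most |U|/2.

Each spoke starts in Y∪S, and its remaining vertices weigh at most Δ in total. Therefore

$$w(Q\setminus Y)\le c\sqrt{2M}\,\Delta=\eta W. \tag{10}$$

Set $\hat v=\operatorname{par}(v)$ for each new seed v∈Q. Give the component U′ the quota |Y∩U′∩K|. These quotas satisfy the validity condition because the cells cover Y.

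**Feasibility.** For y∈Y∪S, follow parents from y until first reaching S∪Q, and call that vertex z(y). Possibly z(y)=y.

If y∈U′, the tree path from z(y) to y has all vertices except the first in Y∩U′. Thus y has a rank in its subtask, and that rank is at most the index of the cell containing z(y).

It remains to check, for each obligation (t,ℓ), that z(t) lies in a cell of index at most ℓ.

* If the obligation comes from a demand (t,a), then z(t) has rank at most a with respect to Y. Apply (i).
* If the obligation is $(\hat v,j-1)$, then $z(\hat v)$ is a proper ancestor of v. Apply (ii).

So the split is valid and every Y∩U′ is feasible. The value of (8) is the cost of Y∪Q. By (10), this is at most cost(Y)+ηW≤(1+η)cost(Y). ∎

### 3.4 Proof of Theorem 2

Let h=⌊log₂ n⌋+1 and

$$M=\bigl\lceil C(h/\varepsilon)^2\ln^2(2h/\varepsilon)\bigr\rceil.$$

For a sufficiently large absolute constant C,

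$$1+hc\sqrt{2M}\le M\qquad\text{and}\qquad\eta\le\frac{\varepsilon}{2h}.$$

A task with U=∅ is trivial. For any other task, the algorithm proceeds as follows.

1. Enumerate items 1–3 of a split. Discard choices that violate the size or obligation conditions.
2. Recursively solve each subtask for every quota from 0 to n.
3. Choose the component quotas by the usual knapsack recurrence.
4. Return the cheapest solution given by Lemma 10, or report infeasibility if there is none.

The size of U at least halves at each level, so there are at most h levels. Each level adds at most c√(2M) source sets. By induction, p≤M throughout.

Lemma 10 shows that every returned solution is feasible. By Lemma 11 and induction, a feasible task with $|U|<2^i$ is solved within a factor $(1+\eta)^i$. The overall ratio is at most

$$(1+\eta)^h\le e^{\varepsilon/2}\le1+\varepsilon.$$

Given the earlier cells, a cell is determined by its seed and its size. There are at most 2M cells. The spokes and in-neighbors are specified by O(M) further vertices. Each task therefore makes $n^{O(M)}$ recursive calls, and the total time is $n^{O(Mh)}$, as claimed.

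Directed Steiner tree itself is the case π=0 and q=|K|. ∎

## 4. Open problems

We do not obtain a polynomial-time scheme for planar directed Steiner tree. To our knowledge, even a polynomial-time constant factor remains open. For undirected node weights, natural next questions are whether time f(ε)·poly(n) is achievable, and whether Theorem 1 extends to Steiner forest or to minor-free graphs. The loss of a factor 1+ε in Theorem 1 cannot be removed unless P=NP, since planar Steiner tree is NP-hard [16].
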